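# Randomly-terminated control problems in near-linear time, without causality assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Andrews and Vladimirsky solved randomly-terminated control problems on graphs in near-linear time, assuming that waiting is always possible and never costs more than moving. We remove these assumptions. For arbitrary costs and edge-dependent termination probabilities, we compute the value function to high accuracy in deterministic near-linear time. This covers all discounted deterministic Markov decision processes, for which the best previous high-accuracy bound was a randomized $\tilde O(m+n^{3/2})$. We then extend the method to the feasibility of arbitrary linear systems with two variables per inequality.

## 1. Introduction

Let $G=(X,E)$ be a directed graph with $n$ vertices and $m\ge4$ edges, in which every vertex has an outgoing edge. Loops and parallel edges are allowed. Traversing $e=(i,j)$ costs $K_e$. The process then terminates with probability $p_e\in(0,1]$, at an additional cost $q_j$. With $c_e=K_e+p_eq_j$, the optimal expected cost $V$ is the unique solution of

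$$V_i=\min_{e=(i,j)}\{c_e+(1-p_e)V_j\}.\tag{1}$$

For arbitrary real $c_e$, this is the general discounted deterministic Markov decision process. Put

$$p_{\min}=\min_e p_e,\qquad R=\max_e \frac{c_e}{p_e}-\min_e\frac{c_e}{p_e}.$$

### Previous results

Andrews and Vladimirsky [AV] solve (1) exactly in $O(m\log n)$ operations by a Dijkstra-like method. They make three assumptions:

- (A1) every vertex has a loop;
- (A2) $K_e=0$ on loops;
- (A3) $K_e\ge0$ on all edges.

These make $V$ monotone along optimal paths. Later work on label-setting methods, such as [GV], also relies on causality conditions of this kind.

Without such conditions, the best bounds I know of are below. The notation $\tilde O$ hides logarithmic factors, including those in the accuracy and in the magnitude of the data.

| Source | Bound | Type |
|---|---|---|
| Value iteration | $O(m\,p_{\min}^{-1}\log(R/\varepsilon))$ | error $\varepsilon$ |
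| Madani, Thorup, Zwick [MTZ] | $O(mn)$ | exact, all $p_e$ equal |
| Karczmarz [K] | $\tilde O(mn+n^{3/2}m^{3/4})$ | exact, randomized |
| Jiang, Kapralov, Li, Sidford [JKLS] | $\tilde O(m+n^{3/2})$ | high accuracy, randomized |

The bound of [K] also holds for feasibility of systems with two variables per inequality (2VPI). The algorithm of [JKLS] solves the more general class of two-sparse linear programs, which are dual to 2VPI programs. On sparse graphs with small $p_{\min}$, none of these bounds is below $n^{3/2}$.

### New results

Logarithms are to base 2. Write

$$\mathcal S(m,W)=m\,\log^2m\,\log\log m\,\log(mW).$$

We count arithmetic operations and comparisons at unit cost. Theorems 1 and 3 use only short numbers on rational input, so they are also near-linear in the bit model.

**Theorem 1.** For every instance of (1) and every $\varepsilon>0$, a deterministic algorithm computes $U$ with $V-\varepsilon\le U\le V$ in

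$$O\big(\mathcal S(m,1/p_{\min})\,\log(2+R/\varepsilon)\big)$$

operations. Run with accuracy $\varepsilon p_{\min}$, it also gives a stationary policy that is $\varepsilon$-optimal from every vertex.

For $e=(i,j)$, let $\Delta_e=c_e+(1-p_e)V_j-V_i\ge0$. Let $\Gamma$ be the smallest positive $\Delta_e$, or $\infty$ if there is none.

**Corollary 2.**

(a) The exact value function and an optimal policy can be computed in $O(\mathcal S(m,1/p_{\min})\log(2+R/\Gamma))$ operations, without knowing $\Gamma$.

(b) Fix any graph and any $p_e$. If the $c_e\in[-1,1]$ are independent with densities at most $\phi$, this exact algorithm uses $O(\mathcal S(m,1/p_{\min})\log(m\phi/p_{\min}))$ operations in expectation.

(c) For $k\ge1$, a randomized algorithm computes $V$ to within $4^{-k}R$, with high probability, in $m^{1+o(1)}k\log(2k)$ operations. This bound does not depend on the $p_e$.

**Theorem 3.** Consider $m$ inequalities $a_e\cdot x\le b_e$ in $n\le2m$ variables, where each $a_e\in[-1,1]^n$ has at most two nonzero entries. For $0<\varepsilon\le1/2$, a deterministic algorithm using $O(\mathcal S(m,1/\varepsilon)\log(1/\varepsilon))$ operations does one of the following:

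- it returns $x\in[-1,1]^n$ with $a_e\cdot x\le b_e+\varepsilon$ for all $e$;
- it correctly reports that the system has no solution in $[-1,1]^n$.

Other boxes and coefficient ranges reduce to this one by scaling.

**Scope.** The algorithms are not strongly polynomial, and I do not claim a worst-case near-linear bound for exact solutions. Theorem 3 concerns feasibility, not optimization. The continuous-space part of [AV] is not treated. Constants are not optimized.

### The idea

Equation (1) is a shortest-path equation with weights $c_e-p_eV_j$, which depend on the unknown $V$. On a block of vertices where $V$ varies by at most $D$, we replace $V_j$ in these weights by a constant. The error on edge $e$ is $O(Dp_e)$. After discounting, these errors sum to $O(D)$ along any walk, however many edges it has.

We arrange overlapping blocks in an order for which $O(\log m\log\log m)$ Gauss–Seidel sweeps give constant accuracy. One more shortest-path computation turns this approximation into an exact subsolution. We can then rescale and repeat.

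## 2. Preliminaries

Write $f_e(x)=c_e+(1-p_e)x$. The right side of (1) is a monotone contraction in the maximum norm. Call $z$ a *subsolution* if $z_i\le f_e(z_j)$ for every edge $e=(i,j)$. Iterating the contraction shows that every subsolution satisfies $z\le V$.

An edge is *tight* if $V_i=f_e(V_j)$. Every vertex has a tight outgoing edge.

Let $\mu(A)$ be the sum of the in- and out-degrees in $G$ of the vertices of $A$. Thus $\mu(X)=2m$.

Near-linear algorithms for negative-weight shortest paths were first obtained in [BNW] and derandomized in [HJS, L]. We use the following bound. Using [HJS] or [L] instead would change only logarithmic factors.

**Theorem A** (Duong [D, Theorem 1.1]). In a directed graph with integer weights at least $-W$, where $W\ge1$, one can deterministically find a negative cycle or compute single-source distances in time $O((m+n\log\log n)\log^2n\log(nW))$.

Given weights $w$ with no negative cycle and terminal costs $b$, define

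$$\operatorname{sp}(w,b)_i=\min\{w(P)+b_j:\ P\text{ is a possibly empty walk from }i\text{ to some }j\}.$$

The vector $y=\operatorname{sp}(w,b)$ satisfies $y\le b$, and $y_i\le w_e+y_j$ on every edge.

A *potential* for $w$ is a vector $z$ with $z_i\le w_e+z_j$ on every edge. Summing along walks gives:

**(P)** If $z$ is a potential for $w$ and $z\le b$, then $w$ has no negative cycle and $z\le\operatorname{sp}(w,b)$.

Theorem A, applied to the reversed graph with an added source, finds a potential or a negative cycle. Once a potential is known, Johnson's reweighting computes $\operatorname{sp}(w,b)$ for any $b$ by one run of Dijkstra's algorithm.

## 3. Ordered covers

The next lemma is a version of the path covers of [HJS] and the padded decompositions of [L, D]. It uses Seymour's ball growing [S] and the light/heavy dichotomy of [BNW]. I include a proof because we need this particular form.

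Put $L=\lceil\log(2m)\rceil$ and $J=L\lceil\log L\rceil$.

**Lemma 4.** Let $G$ have nonnegative edge lengths, let $D>0$, and put $d=D/(4J)$. In $O(m\log^2m)$ operations one can construct a list $C_1,\dots,C_s$ of vertex sets such that:

1. $\operatorname{dist}_G(i,j)\le D$ whenever $i,j$ lie in the same $C_t$.
2. $\sum_t\mu(C_t)\le4m$.
3. For every walk $v_0,\dots,v_r$ of length at most $d$, there are indices $t_0\le\dots\le t_r$ with $v_a\in C_{t_a}$.

*Proof.* We define a recursive procedure $\mathrm{Cover}(A)$, whose output has property 3 for walks in $G[A]$, and call it on $X$. Let $M=\mu(A)$ and $\rho=Jd=D/4$. Call a subset of $A$ *light* if its $\mu$-value is at most $M/2$, and *heavy* otherwise. The procedure maintains a set $F$ of remaining vertices, initially $A$.

**Searching.** An out-search from $v\in F$ grows the out-balls $B_k$ of radius $kd$ around $v$ in $G[F]$, using Dijkstra's algorithm. It *fails* as soon as the settled set becomes heavy. It *succeeds* at the first $k\ge0$ for which $B_{k+1}$ is light and

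$$\mu(B_{k+1})^{1+1/L}\le M^{1/L}\mu(B_k).\tag{2}$$

In-searches are defined in the same way with in-balls.

If the ball $B_J$ of radius $\rho$ is light, the search succeeds. To see this, let $x_k=\log(M/\mu(B_k))$, which lies in $[1,L]$ for $k\le J$. Condition (2) says $x_k\le(1+1/L)x_{k+1}$. If it failed for all $k<J$, we would have $x_0>(1+1/L)^J\ge L$, a contradiction.

A failed search costs $O(M\log m)$. A successful one costs $O(\mu(B_{k+1})\log m)$. This includes the tests of (2). Raised to the power $L$, each test takes $O(\log L)$ integer multiplications, and a test can fail only if the ball has grown.

After a successful search we *carve*: we call $\mathrm{Cover}(B_{k+1})$ and remove only the inner ball $B_k$ from $F$.

**The procedure.** While $F\ne\emptyset$, pick a vertex of $F$ and run its two searches in lockstep. Carve as soon as either succeeds.

If both searches fail at a vertex $o$, leave this loop and let $H$ be the current graph $G[F]$. Both balls of radius $\rho$ around $o$ in $H$ are heavy. Compute all distances to and from $o$ in $H$. Then go through the vertices $v$, skipping those no longer in $F$.

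- If $\operatorname{dist}_H(v,o)>2\rho$, the out-ball of radius $\rho$ around $v$ in $G[F]$ is disjoint from the heavy in-ball of $o$. It is therefore light, and we carve using an out-search from $v$.
- Otherwise, if $\operatorname{dist}_H(o,v)>2\rho$, we carve symmetrically using an in-search.

Call the final set $F$ the *core*. Its vertices are at pairwise distance at most $4\rho=D$ in $G$.

The output consists of the recursive lists from in-searches, in order of carving; then the core, if nonempty; then the recursive lists from out-searches, in reverse order of carving. Every output set is the core of some call, so property 1 holds.

**Property 3.** Consider a walk of length at most $d$ in $G[F]$ just before a carving. For an out-search, the walk stays in $B_{k+1}$ from its first visit to $B_k$ onward. It therefore splits into a prefix in $F\setminus B_k$ and a suffix in $B_{k+1}$, either of which may be empty. For an in-search, it splits into a prefix in $B_{k+1}$ and a suffix in $F\setminus B_k$. In both cases the pieces occur in the order of the output. Induction over the carvings and the recursion gives property 3.

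**Size and time.** The inner balls and the core partition $A$. By (2), the sets $A'$ of the recursive calls satisfy

$$\mu(\text{core})+\sum_{A'}\mu(A')^{1+1/L}\le M^{1+1/L}.$$

By induction, the output of $\mathrm{Cover}(X)$ has total $\mu$-value at most $(2m)^{1+1/L}\le4m$. The same bound holds for the total $\mu$-value of the calls at any one depth.

Each $A'$ is light, so the depth is at most $L$. The work in one call, excluding recursion, is $O((M+\sum\mu(A'))\log m)$. The total is $O(m\log^2m)$. ∎

## 4. The main step

**Proposition 5.** Suppose that $c_e\ge0$ and $p_e\ge\sigma>0$ for all $e$, and that $V\le1$. In $O(\mathcal S(m,1/\sigma))$ operations one can deterministically compute a subsolution $Z$ with $Z\ge V-1/4$.

The rest of this section proves the proposition.

Since $c\ge0$, we have $V\ge0$. Tight edges have $c_e\le V_i\le1$. Replacing each $c_e$ by $\min(c_e,1)$ therefore leaves $V$ a solution of (1), and subsolutions of the new instance are subsolutions of the old one. So assume $0\le c_e\le1$.

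Fix $D=1/32$. Let $\tau$ be the power of two in $(D\sigma/2,D\sigma]$, and let $\langle x\rangle$ denote $x$ rounded up to a multiple of $\tau$. For every edge $e$,

$$x\le\langle x\rangle\le x+Dp_e.\tag{3}$$

Apply Lemma 4 with lengths $\ell_e=\langle c_e\rangle$, and call the resulting sets *blocks*. Every edge satisfies $V_i\le f_e(V_j)\le\ell_e+V_j$. Hence, for every block $C$,

$$\max_CV-\min_CV\le D.\tag{4}$$

### 4.1 Relaxing a block

We maintain a vector $u$ with $V\le u\le1$, initially $u\equiv1$. The operation $\mathrm{Relax}(C)$ has three steps.

1. For $i\in C$, set $g_i=\min\{u_i,\ \min_{e=(i,j)\in E}\langle f_e(u_j)\rangle\}$.
2. Examine the levels $\theta=1,1-D,\dots,0$ in this order. At level $\theta$, give the edges of $G[C]$ the weights $w^\theta_e=\langle c_e-\theta p_e\rangle$. Reject $\theta$ if there is a negative cycle. Otherwise compute, in $G[C]$,
$$y=\operatorname{sp}\big(w^\theta,\ \min(g,\theta+2D)\big).$$
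Accept $\theta$ if $y\ge\theta$ throughout $C$, and reject it otherwise.
3. At the first accepted level, replace $u$ by $y$ on $C$ and stop.

**Lemma 6.** Some level is accepted. The new vector $u'$ satisfies $V\le u'\le u$. Moreover, for every edge $e=(i,j)$,

$$u'_i\le f_e(u_j)+3Dp_e\quad\text{if }i\in C,\tag{5}$$

$$u'_i\le f_e(u'_j)+3Dp_e\quad\text{if }i,j\in C.\tag{6}$$

*Proof.* We first show that whenever a level $\theta$ is examined,

$$V\le\theta+2D\quad\text{on }C.\tag{7}$$

This holds for $\theta=1$. Suppose it holds at $\theta$. Since $u\ge V$, we have $g\ge V$, so the terminal costs $\min(g,\theta+2D)$ are at least $V$.

If $V\ge\theta$ on $C$, every edge of $G[C]$ satisfies

$$w^\theta_e\ge c_e-p_eV_j\ge V_i-V_j.$$

By (P), there is no negative cycle and $y\ge V\ge\theta$, so $\theta$ is accepted.

Rejection therefore implies $\min_CV<\theta$. By (4), $V<\theta+D$ on $C$, which gives (7) at the next level $\theta-D$. Since $V\ge0$, level $0$ is accepted if it is reached.

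Now let $\theta$ be the accepted level. To prove $y\ge V$, take a walk attaining $y$ at a given vertex. Each suffix of this walk also attains $y$ at its own starting vertex. At the last vertex, $y$ equals the terminal cost and so is at least $V$. Moving backwards over an edge $e=(i,j)$ of the walk, and using $y_j\ge\theta$ and $y_j\ge V_j$, we get

$$y_i=w^\theta_e+y_j\ge c_e-\theta p_e+y_j\ge f_e(y_j)\ge f_e(V_j)\ge V_i.$$

Next, $y\le g\le u$ on $C$. With (3), this gives $u'\le u$ and (5).

Finally, $y\le\theta+2D$. So for an edge of $G[C]$,

$$y_i\le w^\theta_e+y_j\le f_e(y_j)+p_e(y_j-\theta+D)\le f_e(y_j)+3Dp_e.$$

This is (6). ∎

### 4.2 Sweeping

A *sweep* relaxes $C_s,C_{s-1},\dots,C_1$ in this order. We perform $N=8/d=1024J$ sweeps.

**Lemma 7.** After $N$ sweeps, $V\le u\le V+4D$.

*Proof.* Define the *excess* $x=u-V-3D$. It is at most $1$ and never increases. On a tight edge $e=(i,j)$, subtracting $V_i=f_e(V_j)$ turns (5) and (6) into

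$$x'_i\le(1-p_e)x_j\quad(i\in C),\qquad x'_i\le(1-p_e)x'_j\quad(i,j\in C).\tag{8}$$

Call a walk $Q=(v_0,\dots,v_r)$ with $r\ge1$ a *segment* if all its edges are tight and $(v_0,\dots,v_{r-1})$ has $\ell$-length at most $d$. We claim that each sweep satisfies

$$x^{\rm after}_{v_0}\le\Big(\prod_{e\in Q}(1-p_e)\Big)\,x^{\rm before}_{v_r}.\tag{9}$$

Choose $t_0\le\dots\le t_{r-1}$ by Lemma 4. For $a<r$, let $\xi_a$ be the excess at $v_a$ just after $C_{t_a}$ is relaxed. Let $\xi_r=x^{\rm before}_{v_r}$. For the edge $e$ of $Q$ from $v_a$ to $v_{a+1}$, we have $\xi_a\le(1-p_e)\xi_{a+1}$:

- If $a<r-1$ and $t_a=t_{a+1}$, this is the second inequality in (8).
- Otherwise $\xi_{a+1}$ was recorded before $C_{t_a}$ was relaxed. Use the first inequality in (8) and the fact that the excess never increases.

Since $x^{\rm after}_{v_0}\le\xi_0$, this proves (9).

Now follow tight edges from an arbitrary vertex $i$. Cut the walk each time the sum of $c_e+p_e$ since the previous cut first exceeds $d$. Since $\ell_e\le c_e+p_e$, each piece is a segment. Let $P=Q_1\cdots Q_N$ consist of the first $N$ pieces. Then

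$$c(P)+p(P)>Nd=8,$$

where $c(P)$ and $p(P)$ are sums over the edges of $P$, with multiplicity.

A tight edge $e=(j,k)$ has $c_e=V_j-V_k+p_eV_k\le V_j-V_k+p_e$. Summing gives $c(P)\le1+p(P)$. Hence $p(P)>7/2$.

Apply (9) to $Q_N$ in the first sweep, to $Q_{N-1}$ in the second, and so on. The final excess at $i$ is at most

$$\prod_{e\in P}(1-p_e)\le\exp(-7/2)<1/32=D.$$

Thus $u\le V+4D$. The lower bound comes from Lemma 6. ∎

### 4.3 From an approximation to a subsolution

Using the final $u$, give all edges $e=(i,j)$ of $G$ the weights

$$w_e=\langle c_e-p_e(u_j-4D)\rangle.$$

By Lemma 7, $w_e\ge c_e-p_eV_j\ge V_i-V_j$. By (P), the vector $Y=\operatorname{sp}(w,u)$ exists and satisfies $V\le Y\le u$. Using (3) and $u_j\ge Y_j$,

$$Y_i\le w_e+Y_j\le c_e-p_eu_j+5Dp_e+Y_j\le f_e(Y_j)+5Dp_e.$$

This says exactly that $Z=Y-5D$ is a subsolution. Also $Z\ge V-5/32\ge V-1/4$.

### 4.4 Running time

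The weights $w^\theta$ do not depend on $u$. For each block and each of the 33 levels, we therefore apply Theorem A only once, and store a potential or the fact that there is a negative cycle. Section 4.3 needs one more application.

These graphs have total size $O(m)$. After division by $\tau$, their weights are integers of magnitude $O(1/\sigma)$. All applications of Theorem A thus cost $O(\mathcal S(m,1/\sigma))$ in total.

Each sweep then needs $O(m\log m)$ operations for Dijkstra's algorithm, and $O(m)$ roundings. A rounding costs $O(\log(1/\tau))$ by binary search. There are $O(\log m\log\log m)$ sweeps, and the cover costs $O(m\log^2m)$. This proves Proposition 5. ∎

All entries of $u$, $Y$ and $Z$ are bounded integer multiples of $\tau$, so they have $O(\log(2/\sigma))$ bits.

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* We use cost scaling, in the spirit of Gabow's and Goldberg's shortest-path algorithms (see [G]).

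Let $a=\min_ec_e/p_e$. For every edge, $f_e(a)\ge a$ and $f_e(a+R)\le a+R$. So the constant $a$ is a subsolution, and $a\le V\le a+R$. If $R=0$ we are done.

Maintain a subsolution $U$ and a number $\delta$ with $V-U\le\delta$, starting from $U\equiv a$ and $\delta=R$. In each *phase*, form the instance with the same $p_e$ and costs

$$c'_e=\frac{f_e(U_j)-U_i}{\delta}\ge0.$$

Substitution in (1) shows that its value function is $(V-U)/\delta\le1$. Let $Z$ be the output of Proposition 5 on this instance, with $\sigma=p_{\min}$. Then $U+\delta Z$ is a subsolution of the original instance, and $V-(U+\delta Z)\le\delta/4$. Replace $(U,\delta)$ by $(U+\delta Z,\delta/4)$. After $O(\log(2+R/\varepsilon))$ phases, $\delta\le\varepsilon$.

For the policy, let $\pi$ choose at each $i$ an edge $e=(i,j)$ minimizing $f_e(U_j)$. Since $U\le V$, this edge has $f_e(U_j)\le V_i$, and so

$$\Delta_e\le f_e(V_j)-f_e(U_j)\le\delta.\tag{10}$$

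The cost $V^\pi$ of the policy satisfies $V^\pi_i-V_i=\Delta_e+(1-p_e)(V^\pi_j-V_j)$. Taking the maximum over $i$ gives $V^\pi-V\le\delta/p_{\min}$. ∎

After $k$ phases, the entries of $(U-a)/R$ are dyadic numbers with $O(k+\log(1/p_{\min}))$ bits. Only rounded weights are ever summed along paths, and the tests (2) use $O(\log^2m)$ bits. This justifies the claim about the bit model for Theorem 1.

*Proof of Corollary 2.* (a) After each phase, compute $\pi$ and evaluate $V^\pi$ exactly. This takes $O(m)$ arithmetic operations: solve one scalar linear equation for each cycle of $\pi$, then substitute backwards. Stop if $V^\pi$ satisfies (1). By (10), once $\delta<\Gamma$ all edges of $\pi$ are tight, and the algorithm stops.

(b) We use the standard isolation argument [MVV]. If $\Delta_e>0$, then deleting $e$ leaves a valid instance with the same value function. That instance does not depend on $c_e$. The event $0<\Delta_e\le x$ therefore confines $c_e$ to an interval of length $x$ determined by the other costs. Hence $\Pr[\Gamma\le x]\le m\phi x$. Since $R\le2/p_{\min}$, integrating this tail bound gives $\mathbb E\log(2+R/\Gamma)=O(\log(m\phi/p_{\min}))$.

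(c) The correctness proof in Section 4 uses rounding only through (3), so we may take $\langle x\rangle=x$. In place of Theorem A, use the Las Vegas algorithm of Hair, Li, Li and Zhang [HLLZ, Theorem 1.1]. It solves single-source shortest paths with real weights in $m^{1+o(1)}$ time with high probability.

For each graph that needs a potential, run this algorithm $O(\log(mk))$ times, with a cutoff at its time bound for that graph. Check each output, and declare a negative cycle if none is a potential. The $k$ phases involve $O(mk)$ such graphs, of total size $O(mk)$ and each of size $O(m)$. A union bound finishes the proof. ∎

**Remark.** Dropping (A3) alone already makes the problem at least as hard as detecting a negative cycle. Given integer weights $K_e\in[-W,W]$, add loops of cost zero, and set $q=0$ and $p_e=p=1/(4n^2W)$. If there is no negative cycle, then $V\ge-nW$. If there is one, circling it has expected cost at most $-1/(np)+1+nW\le-2nW$. Additive error $1/4$ distinguishes the two cases.

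## 6. Two variables per inequality

We now prove Theorem 3.

### 6.1 Monotone form

Check and discard any inequality with $a_e=0$. If some $b_e<-2$, report infeasibility.

We use the standard doubling of variables [ERW, HMNT]. Write each inequality as $\alpha\lambda+\beta\lambda'\le b$, where $\alpha,\beta\in[0,1]$ and $\lambda,\lambda'$ are literals $\pm x_k$. Introduce a variable $y_\lambda$ for each literal, and impose

$$\alpha y_\lambda-\beta y_{-\lambda'}\le b,\qquad\beta y_{\lambda'}-\alpha y_{-\lambda}\le b.$$

Also impose $\pm y_\lambda\le1$ for every literal. Each of these $O(m)$ constraints has the *monotone form*

$$\alpha y_i-\beta y_j\le b,\qquad\alpha,\beta\in[0,1],\quad\alpha+\beta>0,$$

where $i=j$ is allowed.

Let $P_t$ be the set of $y$ that violate each constraint by at most $t$. If the original system has a solution in the box, then $P_0\ne\emptyset$. Conversely, given $y\in P_t$, put $x_k=(y_{x_k}-y_{-x_k})/2$ and clip it to $[-1,1]$. The result violates each original inequality by at most $3t$. So it suffices to find a point of $P_{\varepsilon/3}$ or to conclude that $P_0=\emptyset$.

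Products and quotients of vectors below are coordinatewise. Call $(l,u)$ a *$(t,\kappa)$-frame* if $l,u\in P_t$, the vector $h=u-l$ is strictly positive, and

$$l-\kappa h\le y^*\le u+\kappa h\quad\text{for all }y^*\in P_0.$$

The pair $(-\mathbf1,\mathbf1)$ is a $(4,1)$-frame. We will always have $t\le4$, and therefore $h\le10$.

### 6.2 Reducing the violation

**Lemma 8.** Given a $(t,1)$-frame with $0<t\le4$, in $O(\mathcal S(m,4/t))$ operations one can find a $(31t/32,\,3)$-frame or conclude that $P_0=\emptyset$.

*Proof.* Let $o=(l+u)/2$, and use coordinates $\xi$ defined by $y=o+h\xi/2$. Then $l$ and $u$ correspond to $-\mathbf1$ and $\mathbf1$, and every point of $P_0$ has $\|\xi\|_\infty\le3$. For each constraint put

$$A=\alpha h_i/2,\quad B=\beta h_j/2,\quad H=\max(A,B)\in(0,5],\quad s=b+t-\alpha o_i+\beta o_j.$$

The corresponding constraint of $P_t$ reads $A\xi_i-B\xi_j\le s$. Since $l,u\in P_t$, we have $|A-B|\le s$. Consequently,

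$$|A\xi_i-B\xi_j-H(\xi_i-\xi_j)|\le3s\quad\text{whenever }\|\xi\|_\infty\le3.\tag{11}$$

Let $\tau$ now be the power of two in $(t/20,t/10]$, and let $\langle\cdot\rangle$ round up to a multiple of $\tau$. Consider the system

$$\|\xi\|_\infty\le3,\qquad\xi_i-\xi_j\le\Big\langle\frac{4s-t}{H}\Big\rangle\quad\text{for each constraint.}\tag{12}$$

Clipping the rounded right sides to $[-7,7]$ does not change the solution set. With one extra vertex for the bounds, (12) asks for a potential in a graph whose weights, divided by $\tau$, are integers of magnitude $O(1/t)$. Theorem A solves it.

A point of $P_0$ has $A\xi_i-B\xi_j\le s-t$, so it satisfies (12) by (11). Thus if (12) is infeasible, $P_0=\emptyset$.

Otherwise let $\xi$ solve (12). By (11),

$$A\xi_i-B\xi_j\le7s-t+5\tau\le7s-t/2.$$

Since $s\ge0$, the point $y'$ with coordinates $\xi/8$ lies in $P_{15t/16}$. Hence

$$l'=(l+y')/2,\qquad u'=(u+y')/2$$

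lie in $P_{31t/32}$. In the $\xi$-coordinates we have $l'\le0\le u'$ and $u'-l'=\mathbf1$, while $P_0$ lies in $\{\|\xi\|_\infty\le3\}$. So $(l',u')$ is a $(31t/32,3)$-frame. ∎

### 6.3 Widening the frame

**Lemma 9.** Let $l,u\in P_t$, with $0<t\le4$ and $h=u-l>0$. Let $\kappa\ge1$, and suppose that $y^*\le u+\kappa h$ for all $y^*\in P_0$. For $0<\sigma<1$, one application of Proposition 5 gives $u'\in P_{t+10\sigma}$ such that $u'\ge u$ and

$$y^*\le u'+(\kappa-\tfrac14)h\quad\text{for all }y^*\in P_0.$$

*Proof.* Use coordinates $\xi$ defined by $y=u+h\xi$. For each constraint put

$$A=\alpha h_i,\qquad B=\beta h_j,\qquad s=b+t-\alpha u_i+\beta u_j.$$

The constraint of $P_t$ again reads $A\xi_i-B\xi_j\le s$. Since $u,l\in P_t$, we have $s\ge0$ and $s\ge B-A$.

Build an instance of (1) whose vertices are the variables. For each constraint with $A>0$, add an edge $e=(i,j)$ with

$$c_e=s/A+\sigma,\qquad1-p_e=\min(B/A,\ 1-\sigma).$$

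At every vertex add a loop with $c_e=p_e=1$. Then $c\ge0$, $p_e\ge\sigma$ and $V\le1$.

Let $Z$ be the positive part of the subsolution given by Proposition 5. Since $c\ge0$, it is still a subsolution. Put $u'=u+hZ$.

For a constraint with $A>0$, we have $AZ_i-BZ_j\le s+A\sigma\le s+10\sigma$. For one with $A=0$, we have $-BZ_j\le0\le s$. So $u'\in P_{t+10\sigma}$.

Now take $y^*\in P_0$, and let $\xi$ be the positive part of $(y^*-u)/h$. Then $0\le\xi\le\kappa$. Because $s\ge0$, each constraint with $A>0$ gives $\xi_i\le s/A+(B/A)\xi_j$. Put $\gamma=\min(B/A,1)$. Since $B/A-\gamma\le s/A$,

$$\xi_i\le(\kappa+1)s/A+\gamma\xi_j.$$

The vector $\zeta=\xi/(\kappa+1)$ has entries in $[0,1]$, and $\gamma\le1-p_e+\sigma$. Therefore

$$\zeta_i\le s/A+\gamma\zeta_j\le c_e+(1-p_e)\zeta_j.$$

The inequalities for the added loops hold because $\zeta\le1$. So $\zeta$ is a subsolution, and $Z\ge V-\frac14\ge\zeta-\frac14$. Finally,

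$$\frac{y^*-u'}{h}\le\xi-\zeta+\frac14\le\frac{\kappa^2}{\kappa+1}+\frac14\le\kappa-\frac14,$$

where the last step uses $\kappa\ge1$. ∎

The substitution $y\mapsto-y$ preserves the monotone form. So Lemma 9 has a mirror image that lowers $l$. Both operations can only increase $h$, so each preserves the frame inequality on the other side.

*Proof of Theorem 3.* Start from a $(t,1)$-frame and apply Lemma 8. Unless it reports infeasibility, we obtain a $(31t/32,3)$-frame.

Apply Lemma 9 eight times and its mirror image eight times, with $\sigma=t/10240$. This lowers $\kappa$ from $3$ to $1$ on both sides and adds $160\sigma=t/64$ to the violation. The result is a $(63t/64,1)$-frame.

Starting at $t=4$, we reach $t\le\varepsilon/3$ after $O(\log(1/\varepsilon))$ rounds. Each round costs $O(\mathcal S(m,1/\varepsilon))$ operations. The final $u$ lies in $P_{\varepsilon/3}$, as required. ∎

The vectors $l,u$ remain dyadic and gain $O(\log(1/\varepsilon))$ bits per round. Their entries therefore have $O(\log^2(1/\varepsilon))$ bits throughout, which justifies the claim about the bit model for Theorem 3.
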